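\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{{\rm G}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cW}{{\cal W}}
\newcommand{\bH}{{\bf H}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Cov}{{\rm Cov}}
\newcommand{\sgn}{{\rm sgn}}
\newcommand{\ul}{\underline{\lambda}}
\newcommand{\um}{\underline{\mu}}
\newcommand{\un}{\underline{\nu}}
\newcommand{\ur}{\underline{\rho}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\lms}{\longmapsto}

\begin{document}
\title{Canonical bases and volumes of hive polytopes}
\author{Claude}
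\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The canonical basis in $(V_{\lambda_1}\otimes\ldots\otimes V_{\lambda_n})^{{\rm GL}_m}$
is parametrized by the integral points of a polytope $\{\cW^t\geq 0\}$, where $\cW^t$ is the
tropicalized potential of Goncharov and Shen. For $n=3$ this is the hive polytope, and the number of its
integral points is a Littlewood--Richardson coefficient.

We prove that, for all weights,
$$
\vol\{\cW^t\geq 0\}~\leq~\dim (V_{\lambda_1}\otimes\ldots\otimes V_{\lambda_n})^{{\rm GL}_m}~\leq~
\vol\{\cW^t\geq -1\}.
$$
So the volume of a hive polytope lies between the number of its interior integral points and the number
of all its integral points. The lower bound is a sharp quantitative form of the saturation theorem for
polytopes of full dimension. The two bounds together show that Okounkov's log-concavity conjecture,
which is false as stated, holds for all weights after a shift by $2\rho$.

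The proof is geometric. We show that covariants of weight $(\rho,\ldots,\rho)$ of $n$ decorated flags
generically span every module with highest weights at most $(n-2)\rho$. This is done by a calculation at
the osculating flags of the rational normal curve.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec1}

\subsection{Positive tropical points and volumes}

\subsubsection{Two ways to measure a canonical basis}

Let $m\geq 2$ and $n\geq 3$. Throughout the paper we exclude the case $(m,n)=(2,3)$, where the polytopes
below are points. Set
\begin{equation}\label{dim}
N:=\frac{m(m-1)}{2},\qquad d:=(n-2)N-(m-1).
\end{equation}
Let $\ul=(\lambda_1,\ldots,\lambda_n)$ be a collection of dominant integral weights of ${\rm GL}_m$.
We call it {\it admissible} if the sum of all $mn$ of its entries is zero. Set
$$
c(\ul):=\dim (V_{\lambda_1}\otimes\ldots\otimes V_{\lambda_n})^{{\rm GL}_m}.
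$$

Goncharov and Shen \cite{GS} attach a potential $\cW$ to the space of configurations of $n$ decorated
flags. They show that a canonical basis of invariants is parametrized by the integral tropical
points with boundary data $\ul$ at which $\cW^t\geq 0$. For ${\rm GL}_m$ these are the hives of Knutson
and Tao \cite{KT}, placed on a triangulated $n$-gon. The real tropical points with boundary data $\ul$
form a space $\R^d$, and the positive ones form the {\it hive polytope}
$$
\bH(\ul):=\{h\in \R^d~|~\cW^t(h)\geq 0\}.
$$
We recall the definitions in Section \ref{sec2.1}.

The polytope gives two numbers: the number $c(\ul)$ of its integral points, and its $d$-dimensional
Euclidean volume $\vol(\ul)$. The volume is the leading term of $c(k\ul)$ as $k\to\infty$. For $n=3$ it
is also, up to explicit factors, the density of the spectrum of a sum of two random Hermitian matrices
with given spectra \cite{CZ}. We compare the two numbers for a fixed $\ul$, without passing to a limit.

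\subsubsection{The main result}

Let $2\rho=(m-1,m-3,\ldots,1-m)$ be the sum of the positive roots. Write $\ur=(\rho,\ldots,\rho)$.

\begin{theorem}\label{main}
For every admissible $\ul$ one has
\begin{equation}\label{sandwich}
\vol(\ul)~\leq~ c(\ul)~\leq~\vol(\ul+2\ur).
\end{equation}
\end{theorem}

The polytope $\bH(\ul+2\ur)$ is an integral translate of $\{\cW^t\geq -1\}$, see Lemma \ref{hive}.
So (\ref{sandwich}) is the statement in the abstract. It can also be written using a single polytope:
\begin{equation}\label{interior}
\#\{\mbox{interior integral points of }\bH(\ul)\}~\leq~\vol(\ul)~\leq~
\#\{\mbox{integral points of }\bH(\ul)\}.
\end{equation}

Both inequalities in (\ref{interior}) fail for general polytopes, even with integral vertices. The
tetrahedron with vertices $0$, $e_1$, $e_2$, $e_1+e_2+re_3$ has four integral points and volume $r/6$.
The tetrahedron with vertices $e_1$, $e_2$, $e_3$, $-e_1-e_2-e_3$ has an interior integral point and
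volume $2/3$. Hive polytopes need not have integral vertices \cite{B}. That they contain any
integral point, when non-empty, is the saturation theorem of Knutson and Tao \cite{KT}.
Theorem \ref{main} says that they contain at least as many as their volume. Our proof does not use the
saturation theorem.

\paragraph{Sharpness.}
If $\vol(\ul)>0$, the three terms of (\ref{sandwich}) for $k\ul$ are asymptotically equal as
$k\to\infty$. So neither inequality can be improved by a constant factor.

The threshold $0$ in the lower bound cannot be replaced by a negative constant either. Let $m=2$,
$\lambda_1=(1,-1)$, and $\lambda_i=0$ for $i>1$. Then $c(\ul)=0$. For $\theta>0$, the polytope
$\{\cW^t\geq -\theta\}$ parametrizes the diagonals of a polygon with sides
$2+2\theta,2\theta,\ldots,2\theta$. Its volume is positive as soon as $(n-2)\theta>1$.

\subsection{Log-concavity and other consequences}

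Okounkov \cite{O} conjectured that $\log c(\ul)$ is a concave function of $\ul$ for $n=3$. Chindris,
Derksen and Weyman \cite{CDW} found counterexamples. A fixed shift repairs the conjecture, with no error
factor and no assumption that the weights are large.

\begin{corollary}\label{okounkov}
Let $\ul$ and $\um$ be admissible, let $0<\theta<1$, and suppose that $\un=\theta\ul+(1-\theta)\um$ is
integral. Then
$$
c(\un+2\ur)~\geq~ c(\ul)^{\theta}\,c(\um)^{1-\theta}.
$$
If $c(\ul)$ and $c(\um)$ are both non-zero, then moreover
$$
c(\un+2\ur)^{1/d}~\geq~\theta\, c(\ul)^{1/d}+(1-\theta)\,c(\um)^{1/d}.
$$
\end{corollary}

A single real tropical point already bounds the size of the canonical basis from below.

\begin{corollary}\label{point}
Let $\ul$ be admissible. For every $h\in\bH(\ul)$ one has $c(\ul)\geq \cW^t(h)^d$.
\end{corollary}

Let $K_{\lambda\mu}$ be the multiplicity of an integral weight $\mu$ in $V_\lambda$, where $\lambda$ and
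$\mu$ have the same sum of entries. It counts the integral points of the Gelfand--Tsetlin polytope
${\rm GT}(\lambda,\mu)\subset\R^{(m-1)(m-2)/2}$.

\begin{corollary}\label{kostka}
For $m\geq 3$ one has
$\vol\,{\rm GT}(\lambda,\mu)\leq K_{\lambda\mu}\leq\vol\,{\rm GT}(\lambda+2\rho,\mu)$.
\end{corollary}

\subsection{Covariants of decorated flags}\label{sec1.3}

Let $\G={\rm SL}_m$, and let $\cA=\G/{\rm U}$ be the space of decorated flags. A {\it covariant} of weight
$\um$ with values in a $\G$-module $E$ is a $\G$-equivariant regular map $\cA^n\to E$ which is
homogeneous of degree $\mu_i$ in the $i$-th decorated flag. We write $\kappa\leq\kappa'$ if
$\kappa'-\kappa$ is a sum of positive roots.

\begin{theorem}\label{span}
Let $E$ be a finite dimensional $\G$-module whose irreducible summands have highest weights
$\kappa\leq (n-2)\rho$. Then there are covariants $f_1,\ldots,f_{\dim E}:\cA^n\to E$ of weight $\ur$ whose
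values at a generic point of $\cA^n$ form a basis of $E$.
\end{theorem}

{\bf Example.} For ${\rm SL}_2$ a decorated flag is a non-zero vector $v\in\C^2$. Let $n=4$, and let
$\Delta_{ij}=\det(v_i,v_j)$. The covariants $\Delta_{34}v_1v_2$, $\Delta_{24}v_1v_3$, $\Delta_{14}v_2v_3$
are linear in each vector. Generically they form a basis of $S^2\C^2$.

\vskip 2mm
Theorem \ref{span} is the main new ingredient. It is used as follows. The volume $\vol(\ul)$ is an
average, over the irreducible modules $E$ from Theorem \ref{span}, of the ratios
$$
\frac{\dim\{\mbox{covariants of weight $\ul-\ur$ with values in $E$}\}}{\dim E}.
$$
Pairing with covariants of weight $\ur$ bounds each ratio from above by $c(\ul)$. Multiplying
invariants by covariants of weight $\ur$ bounds it from below by $c(\ul-2\ur)$. The weight $\ur$ in
Theorem \ref{span} cancels the shift $-\ur$ exactly, and so the lower bound in (\ref{sandwich}) has no loss.

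\subsection{Earlier work}

Narayanan \cite{N} compared $c(\ul)$ with volumes for $n=3$ by placing a unit cube around each integral
hive. This gives $\vol\{\cW^t\geq 2\}\leq c(\ul)\leq\vol\{\cW^t\geq -2\}$. He deduced approximate
log-concavity for weights deep inside the Littlewood--Richardson cone. The lower bound obtained this way
is zero unless the polytope is thick, so it does not imply saturation for thin polytopes. Bounds of a different kind
for Kostka numbers, in terms of capacity, were given by Leake and Zhang \cite{LZ}.

King, Tollu and Toumazet \cite{KTT} conjectured that for $n=3$ the polynomial $k\mapsto c(k\ul)$ has
non-negative coefficients. That would imply the lower bound in (\ref{sandwich}) for $n=3$. Ferudun \cite{F} gave a
computer-assisted proof of their conjecture for $m\leq 5$. Our argument gives no information on individual
coefficients.

The expression of the volume through multiplicities shifted by $\rho$ is due to Coquereaux and Zuber
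\cite{CZ}; see also \cite{CMZ}. Etingof and Rains \cite{ER} proved that its coefficients are
non-negative, using Littelmann's contraction of representations. Proposition \ref{contraction} below is a
finite version of these results. Its proof follows \cite[Proposition 2.1]{ER}.

The covariant in Section \ref{sec3.1} is a variant of the determinantal semi-invariants of Schofield
\cite{S}, which Derksen and Weyman \cite{DW} used to prove saturation. The use of osculating flags in
place of generic ones goes back to Eisenbud and Harris \cite{EH}.

\subsection{Concluding remarks}

\paragraph{1. Other groups.}
We prove Theorems \ref{main} and \ref{span} only in type $A$. The character calculation of Section
\ref{sec4} has an analog for every simply connected semisimple group. The calculation of Section
\ref{sec3} uses that all fundamental modules are exterior powers of one module, and we do not know whether
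Theorem \ref{span} holds in general.

\paragraph{2. Polytopes of smaller dimension.}
The lower bound is empty when $\dim\bH(\ul)<d$. This happens, for example, if some $\lambda_i$ is not
regular. We do not prove the corresponding inequality for the volume of $\bH(\ul)$ in its affine span. In
particular the method does not settle the question of Kapovich and Millson \cite{KM} on saturation for all
simply-laced groups.

\paragraph{Organization of the paper.}
Section \ref{sec2} contains the definitions and an inequality between multiplicities, Theorem
\ref{finite}, from which we derive Theorem \ref{main}. Theorem \ref{span} is proved in Section \ref{sec3},
and Theorem \ref{finite} in Section \ref{sec4}. The corollaries are proved in Section \ref{sec5}.

\section{Main definitions and results}\label{sec2}

\subsection{Hives and the potential}\label{sec2.1}

Fix a triangulation of a convex $n$-gon. Subdivide each of its triangles by the grid
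$$
\{(a,b,c)\in\Z_{\geq0}^3~|~a+b+c=m\}.
$$
There are $(n-2)\binom{m-1}{2}+(n-3)(m-1)=d$ grid points in the interior of the polygon.

Let $\ul\in(\R^m)^n$ have sum of entries zero. Consider the real functions $h$ on the grid which vanish at
the first vertex of the polygon, and whose successive increments along the $i$-th side, going around the
polygon, are the entries of $\lambda_i$. Their values at the interior points identify them with $\R^d$.

Each unit rhombus inside a triangle of the triangulation gives an affine {\it rhombus function} on
$\R^d$. It is the sum of the values at the obtuse vertices minus the sum at the acute ones:
\begin{equation}\label{rhombus}
h_{a,b+1,c}+h_{a,b,c+1}-h_{a+1,b,c}-h_{a-1,b+1,c+1},\qquad a+b+c=m-1,~~a\geq1,
\end{equation}
and similarly in the other two directions. Let $\cW^t=\cW^t_{\ul}$ be the minimum of all rhombus
functions. By \cite[Section 3.1]{GS}, this is the tropicalized potential, $h$ being the negative of the
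special tropical coordinates. Set
$$
\bH(\ul)=\{\cW_{\ul}^t\geq0\}\subset\R^d,\qquad \vol(\ul)=\vol\,\bH(\ul).
$$

For admissible $\ul$ one has
\begin{equation}\label{count}
c(\ul)=\#\big(\bH(\ul)\cap\Z^d\big).
\end{equation}
For $n=3$ this is the hive form of the Littlewood--Richardson rule \cite{KT}, \cite{B}. The general case
follows by summing over the weights on the diagonals. Since (\ref{count}) is finite for all multiples of
$\ul$, the rational polyhedron $\bH(\ul)$ is bounded.

\begin{lemma}\label{hive}
i) No rhombus function is constant on $\R^d$.

ii) If some $\lambda_i$ has two equal consecutive entries, then $\vol(\ul)=0$.

iii) There is a $u\in\Z^d$ such that $\cW^t_{\ul+2\theta\ur}(h+\theta u)=\cW^t_{\ul}(h)+\theta$ for all
$\ul$, $h$ and $\theta\in\R$.
\end{lemma}

\begin{proof}
i) Let $m\geq3$. If $a\geq2$, the last vertex in (\ref{rhombus}) is interior to its triangle. If $a=1$,
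then $b+c\geq1$, and one of the first two vertices is interior. If $m=2$, then $n\geq4$, so each triangle
has a side which is a diagonal. Its midpoint occurs in all three rhombi of the triangle.

ii) The difference of two consecutive entries of $\lambda_i$ is the sum of two rhombus functions. They
belong to the two rhombi which have an obtuse vertex at the corresponding boundary point. If the
difference is zero, both functions vanish on $\bH(\ul)$. Now use i).

iii) Take $u_{a,b,c}=ab+bc+ca$ on each triangle. These functions agree on the diagonals. The increments of $u$
along each side are the entries of $2\rho$, and each expression (\ref{rhombus}) equals $1$ on $u$.
\end{proof}

By i), the interior integral points of $\bH(\ul)$ are those with $\cW^t\geq1$. By iii), their number is
$c(\ul-2\ur)$. Here and below we set $c=0$ on collections which are not dominant. So (\ref{sandwich}) for
all $\ul$ is equivalent to (\ref{interior}) for all $\ul$.

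\begin{lemma}\label{limit}
Let $\ul$ be admissible. Let $\underline{\delta}\in(\Z^m)^n$ be such that $k\ul+\underline{\delta}$ is
admissible for all large $k$. Then $k^{-d}c(k\ul+\underline{\delta})\to\vol(\ul)$ as $k\to\infty$.
\end{lemma}

\begin{proof}
The number $c(k\ul+\underline{\delta})$ counts the points of $\frac1k\Z^d$ in
$\bH(\ul+\underline{\delta}/k)$. Given $0<\varepsilon<1$, for large $k$ this polytope lies between
$\{\cW^t_{\ul}\geq\varepsilon\}$ and $\{\cW^t_{\ul}\geq-\varepsilon\}$. These two polytopes are bounded by
Lemma \ref{hive} iii). So all limit points of our sequence lie between their volumes. By Lemma
\ref{hive} i), the set $\{\cW^t_{\ul}=0\}$ has measure zero. Hence both volumes tend to $\vol(\ul)$ as
$\varepsilon\to0$.
\end{proof}

\subsection{Covariants}\label{sec2.2}

From now on $\G={\rm SL}(V)$, where $V=\C^m$. Denote by ${\rm H}$ its diagonal torus, by $W$ the Weyl
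group, and by ${\rm Q}\subset{\rm P}$ the root and weight lattices. The fundamental weights are
$\omega_j$, and $\rho=\sum_j\omega_j$. Restricting an admissible $\ul$ to $\G$ does not change $c(\ul)$.
Conversely, dominant weights of $\G$ with sum in ${\rm Q}$ lift to an admissible collection.

\begin{definition}
Let $\um$ be a collection of $n$ dominant weights of $\G$, and $E$ a finite dimensional $\G$-module. The
space $\Cov(\um;E)$ consists of the $\G$-equivariant regular maps $f:\cA^n\to E$ such that
$$
f(g_1t_1{\rm U},\ldots,g_nt_n{\rm U})=\prod_i\mu_i(t_i)\cdot f(g_1{\rm U},\ldots,g_n{\rm U}),
\qquad t_i\in{\rm H}.
$$
Its dimension is denoted by $c(\um;E)$.
\end{definition}

The regular functions on $\cA$ of degree $\mu$ form the module $V_\mu^*$. Therefore
$$
\Cov(\um;E)={\rm Hom}_{\G}(V_{\mu_1}\otimes\ldots\otimes V_{\mu_n},E),\qquad c(\um;\C)=c(\um).
$$

\begin{lemma}\label{twosided}
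Let $E$ be as in Theorem \ref{span}. Then for every dominant $\um$,
$$
c(\um;E)\leq\dim E\cdot c(\um+\ur),\qquad\quad c(\um+\ur;E)\geq\dim E\cdot c(\um).
$$
\end{lemma}

\begin{proof}
The involution $-w_0$ fixes $\rho$ and preserves the order on weights. So Theorem \ref{span} applies to
both $E$ and $E^*$. Let $f_a$ and $f_a'$ be the covariants it provides. Consider the linear maps
\begin{align*}
\Cov(\um;E)&\lra\Cov(\um+\ur;\C)^{\dim E},& g&\lms\big(\langle f'_a,g\rangle\big)_a,\\
\Cov(\um;\C)^{\dim E}&\lra\Cov(\um+\ur;E),& (g_a)_a&\lms\textstyle\sum_a g_af_a.
\end{align*}
On a dense open subset of the irreducible variety $\cA^n$, the $f_a$ form a basis of $E$ and the $f'_a$
form a basis of $E^*$. Hence both maps are injective.
\end{proof}

\subsection{An inequality for stretched multiplicities}

Let $\omega$ be the smallest dominant weight in $(n-2)\rho+{\rm Q}$. It is $0$ if $n$ is even or $m$ is
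odd, and $\omega_{m/2}$ otherwise. The module $V_\omega$ is self-dual, and its weights form one
$W$-orbit. It serves only to correct the central character.

\begin{theorem}\label{finite}
Let $\ul$ be admissible, with all $\lambda_i$ regular. Let $k$ be a positive integer prime to $m$. Then
$$
k^d\,c(\ul-2\ur)~\leq~\frac{c(k\ul-\ur;V_\omega)}{\dim V_\omega}~\leq~k^d\,c(\ul).
$$
\end{theorem}

If $n$ is even or $m$ is odd, the middle term is simply $c(k\ul-\ur)$. Theorem \ref{finite} is proved in
Section \ref{sec4}.

\begin{proof}[Proof of Theorem \ref{main}]
First let all $\lambda_i$ be regular. For $k\geq2$ one has
$$
V_{k\lambda_1-\rho}\otimes V_\omega=\bigoplus_{\gamma\in W\omega}V_{k\lambda_1-\rho+\gamma}.
$$
The weights $(\gamma-\rho,-\rho,\ldots,-\rho)$ have sum in ${\rm Q}$. So they lift to a collection
$\underline{\delta}_\gamma\in(\Z^m)^n$ with sum of entries zero, and
$$
c(k\ul-\ur;V_\omega)=\sum_{\gamma\in W\omega}c(k\ul+\underline{\delta}_\gamma).
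$$
The sum has $\dim V_\omega$ terms. Divide the inequalities of Theorem \ref{finite} by $k^d$, and let
$k\to\infty$ through the integers prime to $m$. Lemma \ref{limit} gives
\begin{equation}\label{regular}
c(\ul-2\ur)~\leq~\vol(\ul)~\leq~ c(\ul).
\end{equation}

Now let $\ul$ be any admissible collection. The lower bound in (\ref{sandwich}) follows from
(\ref{regular}) if all $\lambda_i$ are regular, and from Lemma \ref{hive} ii) otherwise. The upper bound
follows from (\ref{regular}) applied to the regular collection $\ul+2\ur$.
\end{proof}

\section{Osculating flags and proof of Theorem \ref{span}}\label{sec3}

\subsection{A covariant with values in polyvectors}\label{sec3.1}

Set $D:=(n-1)(m-1)-1$ and $M:=(n-2)N$. Let $\cP\subset V[z]$ be the space of $V$-valued polynomials of
degree at most $D$. It is a $\G$-module of dimension
$$
m(D+1)=(2n-2)N=nN+M.
$$
Fix distinct points $y_1,\ldots,y_{n-1}\in\C$, and put $y_n=\infty$. For $0\leq b\leq m-2$ define
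$\G$-equivariant maps $J_{i,b}:\cP\to V$ as follows. If $i<n$, then $J_{i,b}(p)$ is the coefficient of
$(z-y_i)^b$ in the expansion of $p$ at $y_i$. If $i=n$, it is the coefficient of $z^{D-b}$ in $p$.

A decorated flag ${\rm A}_i$ gives a flag $F^i_1\subset\ldots\subset F^i_{m-1}\subset V$ and generators
$f^i_{(j)}$ of the lines $\Lambda^jF^i_j$. The map ${\rm A}_i\mapsto f^i_{(j)}$ is regular,
$\G$-equivariant, and of degree $\omega_j$. Contracting $f^i_{(j)}$ with the volume form of $V$ we get a
generator
$$
\varphi^i_j\in\Lambda^{m-j}(V/F^i_j)^*\subset\Lambda^{m-j}V^*.
$$
Since $\sum_{b=0}^{m-2}(m-1-b)=N$, we can set
\begin{equation}\label{Psi}
\Psi({\rm A}_1,\ldots,{\rm A}_n):=\bigwedge_{i=1}^n\bigwedge_{b=0}^{m-2}J_{i,b}^*\,\varphi^i_{b+1}
~\in~\Lambda^{nN}\cP^*\cong\Lambda^M\cP.
\end{equation}
The last isomorphism is given by a volume form on $\cP$, which is $\G$-invariant. Each $f^i_{(j)}$ enters
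(\ref{Psi}) linearly. Therefore
$$
\Psi\in\Cov(\ur;\Lambda^M\cP).
$$

Consider the subspace
$$
K:=\{p\in\cP~|~J_{i,b}(p)\in F^i_{b+1}\mbox{ for all }i,b\}.
$$
It is defined by $nN$ linear equations, and (\ref{Psi}) is their wedge product. So if $\dim K=M$, then
$\Psi({\rm A}_1,\ldots,{\rm A}_n)$ is a non-zero element of the line $\Lambda^MK$.

\subsection{The subspace $K$ for osculating flags}

Pick a basis $e_0,\ldots,e_{m-1}$ of $V$. Consider the rational normal curve and its derivatives:
$$
s(z)=\sum_{a=0}^{m-1}\frac{z^a}{a!}\,e_a,\qquad
s_b(z):=\frac{d^bs}{dz^b}=\sum_{a\geq b}\frac{z^{a-b}}{(a-b)!}\,e_a.
$$
The vectors $s_0,\ldots,s_{m-1}$ form a basis of the $\C[z]$-module $V[z]$, and $s_b=0$ for $b\geq m$. The
{\it osculating flags} at the points $y_i$ are
\begin{equation}\label{osc}
F^i_j=\langle s_0(y_i),\ldots,s_{j-1}(y_i)\rangle\quad(i<n),\qquad\quad
F^n_j=\langle e_{m-j},\ldots,e_{m-1}\rangle.
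\end{equation}
Set $\Pi(z):=\prod_{i<n}(z-y_i)$ and $L_b:=(n-2)(m-1-b)$.

\begin{lemma}\label{kernel}
For the flags (\ref{osc}) one has
$$
K=\bigoplus_{b=0}^{m-2}\big\{\Pi(z)^b\,r(z)\,s_b(z)~|~r\in\C[z],~\deg r<L_b\big\}.
$$
In particular $\dim K=\sum_bL_b=M$.
\end{lemma}

\begin{proof}
Write $p\in V[z]$ as $p=\sum_{b=0}^{m-1}q_bs_b$ with $q_b\in\C[z]$.

Let $i<n$. We claim that the conditions at $y_i$ hold if and only if $(z-y_i)^b$ divides $q_b$ for all
$b$. By the Leibniz rule,
$$
p^{(c)}=\sum_b\sum_{a=0}^c\binom{c}{a}q_b^{(c-a)}s_{b+a}.
$$
If the divisibility holds, only the terms with $c-a\geq b$ survive at $y_i$. So
$p^{(c)}(y_i)\in F^i_{c+1}$. This proves one inclusion. Both sets of conditions define subspaces of
codimension $N$ in $V[z]$, so the subspaces coincide.

Now consider the conditions at $\infty$, together with the bound $\deg p\leq D$. They say that the
coordinate of $p$ along $e_a$ has degree at most $D-(m-1-a)$, for every $a$. Give $z^ce_a$ the weight
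$c-a$. Then they say that $p$ involves only weights $\leq D-m+1$. The vectors $z^cs_b$ form a homogeneous
basis of $V[z]$, of weights $c-b$. So the conditions are equivalent to $\deg q_b\leq D-m+1+b$.

Thus $p\in K$ if and only if $q_b=\Pi^br_b$, where
$$
\deg r_b\leq D-m+1+b-(n-1)b=L_b-1.
$$
For $b=m-1$ this means $r_b=0$.
\end{proof}

\subsection{Evaluation maps}

Let $L:=L_0$. Let $j_1,\ldots,j_L$ be a sequence containing each of the numbers $1,\ldots,m-1$ exactly
$n-2$ times. Then
\begin{equation}\label{conjugate}
\#\{l~|~j_l>b\}=L_b,\qquad\sum_lj_l=M.
\end{equation}
We will use the following module and index set:
$$
{\bf E}:=\bigotimes_{l=1}^L\Lambda^{j_l}V,\qquad
I:=\{(l,u)~|~1\leq l\leq L,~0\leq u<j_l\}.
$$
The set $I$ has $M$ elements. We order it lexicographically.

Given points $x_1,\ldots,x_L\in\C$ and non-negative integers ${\bf a}=(a_{l,u})_{(l,u)\in I}$, define
\begin{equation}\label{ev}
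{\rm ev}_{\bf a}:\Lambda^M\cP\lra{\bf E},\qquad
\bigwedge_{\beta\in I}p_\beta\lms\sum_{\sigma}\sgn(\sigma)\bigotimes_{l=1}^L
\bigwedge_{u=0}^{j_l-1}p_{\sigma(l,u)}^{(a_{l,u})}(x_l).
\end{equation}
Here $\sigma$ runs through the permutations of $I$, and $p^{(a)}$ is the $a$-th derivative. The map
${\rm ev}_{\bf a}$ is linear and $\G$-equivariant. So ${\rm ev}_{\bf a}\circ\Psi\in\Cov(\ur;{\bf E})$.

\begin{proposition}\label{key}
One can choose the points $y_i$ and $x_l$ so that the values of the covariants
${\rm ev}_{\bf a}\circ\Psi$ at decorated flags lying over (\ref{osc}) span ${\bf E}$.
\end{proposition}

We need the following lemma. Given $a=(a_0,\ldots,a_{j-1})\in\Z_{\geq0}^j$, set
$$
\Theta(a):=\sum_{\tau}\sgn(\tau)\,X^{a_0+\tau(0)}\wedge\ldots\wedge X^{a_{j-1}+\tau(j-1)}
~\in~\Lambda^j\big(\C[X]/X^m\big),
$$
where $\tau$ runs through the permutations of $\{0,\ldots,j-1\}$.

\begin{lemma}\label{theta}
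The elements $\Theta(a)$ span $\Lambda^j(\C[X]/X^m)$.
\end{lemma}

\begin{proof}
It suffices to prove this in $\Lambda^j\C[X]$. Identify the latter with the space of alternating
polynomials in $X_0,\ldots,X_{j-1}$, sending a wedge of monomials to the alternation of their product. Let
$\Delta=\sum_\tau\sgn(\tau)\prod_uX_u^{\tau(u)}$ be the Vandermonde determinant. Then $\Theta(a)$ is the
alternation of $\Delta\cdot\prod_uX_u^{a_u}$. This is $\Delta$ times the symmetrization of
$\prod_uX_u^{a_u}$. Every alternating polynomial is $\Delta$ times a symmetric one.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We move all the points far apart and calculate the limit of (\ref{ev}).

\vskip 1mm
{\it Step 1. A basis of $K$.} Fix distinct complex numbers
$\eta_1,\ldots,\eta_{n-1},\xi_1,\ldots,\xi_L$. For $t\in\C^*$ put
$$
y_i=\eta_i/t,\qquad x_l=\xi_l/t,\qquad\pi(z):=\prod_{i<n}(z-\eta_i).
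$$
Then $\Pi(z)$ is proportional to $\pi(tz)$. Let $\beta=(l',b)\in I$, and write $b(\beta):=b$. By
(\ref{conjugate}) and Lagrange interpolation, there is a unique polynomial $q_\beta=\pi^br$ with
$\deg r<L_b$ such that
\begin{equation}\label{lagrange}
q_\beta(\xi_l)=\delta_{l,l'}\qquad\mbox{for all $l$ with $j_l>b$}.
\end{equation}
It does not depend on $t$. By Lemma \ref{kernel}, the polynomials
$$
p_\beta(z):=q_\beta(tz)\,s_{b(\beta)}(z),\qquad\beta\in I,
$$
form a basis of $K$. So the value of $\Psi$ is a non-zero multiple of $\bigwedge_\beta p_\beta$. It remains to
show that for some $t\neq0$ the vectors ${\rm ev}_{\bf a}(\bigwedge_\beta p_\beta)$ span ${\bf E}$.

\vskip 1mm
{\it Step 2. Moving frames.} In the $l$-th tensor factor of ${\bf E}$, identify $V$ with $\C[X]/X^m$ by
sending $s_b(x_l)$ to $X^b$. This depends on $l$ and $t$, but not on ${\bf a}$, so it does not affect
spanning. By the Leibniz rule, $p_\beta^{(a)}(x_l)$ becomes
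$$
\sum_{c=0}^a\binom{a}{c}\,t^c\,q_\beta^{(c)}(\xi_l)\,X^{b(\beta)+a-c}.
$$
This is a polynomial in $t$ with constant term $q_\beta(\xi_l)X^{a+b(\beta)}$. Hence
${\rm ev}_{\bf a}(\bigwedge_\beta p_\beta)$ becomes a polynomial function $v_{\bf a}(t)$ with values in the fixed space
$\bigotimes_l\Lambda^{j_l}(\C[X]/X^m)$, and
\begin{equation}\label{constant}
v_{\bf a}(0)=\sum_\sigma\sgn(\sigma)\bigotimes_{l=1}^L\bigwedge_{u=0}^{j_l-1}
q_{\sigma(l,u)}(\xi_l)\,X^{a_{l,u}+b(\sigma(l,u))}.
\end{equation}

{\it Step 3. The constant term.} Group the terms of (\ref{constant}) according to the partition of $I$
into the sets
$$
B_l:=\{\sigma(l,u)~|~0\leq u<j_l\}.
$$
Within a group, the scalar $\prod_l\prod_{\beta\in B_l}q_\beta(\xi_l)$ is a common factor. If two elements
of some $B_l$ have the same value of $b$, interchanging them changes only the sign of a term. Such a group
contributes zero.

So we may assume that $b$ takes $j_l$ distinct values on each $B_l$. Then
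$$
\sum_{\beta\in B_l}b(\beta)~\geq~0+1+\ldots+(j_l-1).
$$
Summed over $l$, both sides give $\sum_{\beta\in I}b(\beta)$. Therefore equality holds for each $l$, and the
values of $b$ on $B_l$ are exactly $0,\ldots,j_l-1$.

In particular $j_l>b(\beta)$ for all $\beta\in B_l$, so (\ref{lagrange}) applies. The common factor is
therefore zero unless $B_l=\{(l,0),\ldots,(l,j_l-1)\}$ for every $l$, in which case it is $1$. We get
$$
v_{\bf a}(0)=\bigotimes_{l=1}^L\Theta(a_{l,0},\ldots,a_{l,j_l-1}).
$$

{\it Step 4.} By Lemma \ref{theta} the vectors $v_{\bf a}(0)$ span
$\bigotimes_l\Lambda^{j_l}(\C[X]/X^m)$. Choose a basis among them. The determinant of the corresponding
vectors $v_{\bf a}(t)$ is a polynomial in $t$ which does not vanish at $0$. So it does not vanish at some
$t\neq0$.
\end{proof}

\subsection{Proof of Theorem \ref{span}}

Let $\mu=(n-2)(m-1,\ldots,1,0)$. By (\ref{conjugate}), the parts of the conjugate partition $\mu'$ are the
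numbers $j_l$. A dominant weight $\kappa\leq(n-2)\rho$ is represented by a partition $\kappa$ of $M$, with at
most $m$ parts, which is dominated by $\mu$. By Pieri's rule, the multiplicity of $V_\kappa$ in ${\bf E}$ is
the Kostka number $K_{\kappa'\mu'}$. It is positive, since $\kappa'$ dominates $\mu'$.

Thus every module $E$ as in the theorem is a quotient of a direct sum of copies of ${\bf E}$. By
Proposition \ref{key}, the values of $\Cov(\ur;E)$ at some point of $\cA^n$ span $E$. Choose $\dim E$
covariants whose values there form a basis. They form a basis on a non-empty Zariski open subset. \qed

\section{Steinberg characters and proof of Theorem \ref{finite}}\label{sec4}

Fix a positive integer $k$ prime to $m$. Denote by $\chi_\mu\in\Z[{\rm P}]^W$ the character of $V_\mu$.
Define linear operators $\psi$ and $\phi$ on $\Z[{\rm P}]$ by
$$
\psi(e^\nu)=e^{k\nu},\qquad
\phi(e^{\nu})=\begin{cases}e^{\nu/k}&\mbox{if }\nu\in k{\rm P},\\ 0&\mbox{otherwise.}\end{cases}
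$$
Let $A=\sum_{w}\sgn(w)e^{w\rho}$ be the Weyl denominator. The Steinberg character is
\begin{equation}\label{steinberg}
S:=\chi_{(k-1)\rho}=\frac{\psi(A)}{A}
=e^{(k-1)\rho}\prod_{\alpha>0}\big(1+e^{-\alpha}+\ldots+e^{-(k-1)\alpha}\big).
\end{equation}
For a regular dominant weight $\lambda$, the Weyl character formula gives
\begin{equation}\label{factor}
\chi_{k\lambda-\rho}=\psi(\chi_{\lambda-\rho})\,S.
\end{equation}

\begin{proposition}\label{contraction}
The element $\phi(S^{n-2}\chi_\omega)$ is the character of a self-dual $\G$-module $R_k$. Moreover:

i) $\dim R_k=k^d\dim V_\omega$.

ii) Every weight $\nu$ of $R_k$ satisfies $\nu\leq(n-2)\rho$.

iii) If all $\lambda_i$ are regular dominant, then $c(k\ul-\ur;V_\omega)=c(\ul-\ur;R_k)$.
\end{proposition}

\begin{proof}
For $f\in\Z[{\rm P}]^W$, let $\langle f\rangle$ be the multiplicity of the trivial character in $f$. By the
Weyl integration formula, it is $(-1)^N|W|^{-1}$ times the constant term of $fA^2$. For any
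$f,g\in\Z[{\rm P}]$, the elements $\psi(f)g$ and $f\phi(g)$ have the same constant term. Since
$S^2A^2=\psi(A^2)$, we get
\begin{equation}\label{adjoint}
\langle\psi(f)\,g\,S^2\rangle=\langle f\,\phi(g)\rangle,\qquad f,g\in\Z[{\rm P}]^W.
\end{equation}

Take $g=S^{n-2}\chi_\omega$. By (\ref{adjoint}) and (\ref{factor}), for every dominant $\kappa$,
$$
\langle\chi_\kappa\,\phi(g)\rangle=\langle\chi_{k(\kappa+\rho)-\rho}\,S\,g\rangle\geq0.
$$
So $\phi(g)$ is the character of a module $R_k$. It is self-dual because $S$ and $\chi_\omega$ are.

\vskip 1mm
i) The dimension of $R_k$ is the sum of the coefficients of $g$ at the weights in $k{\rm P}$. This is the
average of $g$ over the group $\{t\in{\rm H}~|~t^k=1\}$, which has $k^{m-1}$ elements. By
(\ref{steinberg}), $S$ vanishes at such a $t$ unless $\alpha(t)=1$ for all roots $\alpha$. In the latter
case $t$ is central, so $t^m=1$, and hence $t=1$. Since $n\geq3$ and $S(1)=k^N$, the average is
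$$
k^{-(m-1)}\,k^{(n-2)N}\dim V_\omega=k^d\dim V_\omega.
$$

ii) If $\nu$ is a weight of $R_k$, then $k\nu$ occurs in $g$. So
$$
k\nu~\leq~(n-2)(k-1)\rho+\omega~\leq~(n-2)k\rho.
$$
Thus $k\big((n-2)\rho-\nu\big)$ is a sum of positive roots. As $k$ is prime to $|{\rm P}/{\rm Q}|=m$, the weight
$(n-2)\rho-\nu$ lies in ${\rm Q}$. So it is a sum of positive roots too.

\vskip 1mm
iii) Put $f=\prod_i\chi_{\lambda_i-\rho}$. Using self-duality, (\ref{factor}) and (\ref{adjoint}), we get
$$
c(k\ul-\ur;V_\omega)=\langle\psi(f)\,S^n\chi_\omega\rangle=\langle f\,\phi(g)\rangle=c(\ul-\ur;R_k).
\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
By Proposition \ref{contraction} ii), Lemma \ref{twosided} applies to $E=R_k$. Use its first inequality with
$\um=\ul-\ur$, and its second inequality with $\um=\ul-2\ur$. We get
$$
\dim R_k\cdot c(\ul-2\ur)~\leq~c(\ul-\ur;R_k)~\leq~\dim R_k\cdot c(\ul).
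$$
If $\ul-2\ur$ is not dominant, the left inequality holds trivially. It remains to substitute parts i) and
iii) of Proposition \ref{contraction}.
\end{proof}

\section{Proofs of the corollaries}\label{sec5}

The rhombus functions are linear in the pair $(\ul,h)$. So for $\theta,\theta'\geq0$,
\begin{equation}\label{minkowski}
\theta\,\bH(\ul)+\theta'\,\bH(\um)\subset\bH(\theta\ul+\theta'\um).
\end{equation}

\paragraph{Proof of Corollary \ref{okounkov}.}
If $c(\ul)$ or $c(\um)$ is zero, there is nothing to prove. Otherwise $\bH(\ul+2\ur)$ and $\bH(\um+2\ur)$
are non-empty. By Theorem \ref{main}, (\ref{minkowski}) and the Brunn--Minkowski inequality,
\begin{align*}
c(\un+2\ur)^{1/d}\geq\vol(\un+2\ur)^{1/d}
&\geq\theta\,\vol(\ul+2\ur)^{1/d}+(1-\theta)\,\vol(\um+2\ur)^{1/d}\\
&\geq\theta\,c(\ul)^{1/d}+(1-\theta)\,c(\um)^{1/d}.
\end{align*}
The first claim follows by the inequality between the arithmetic and geometric means. \qed

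\paragraph{Proof of Corollary \ref{point}.}
Let $\theta=\cW^t(h)$. By Lemma \ref{hive} iii), $h-\theta u\in\bH(\ul-2\theta\ur)$. So by
(\ref{minkowski}) the polytope $\bH(\ul)$ contains a translate of $\theta\,\bH(2\ur)$. Applying Theorem
\ref{main} twice, we get
$$
c(\ul)\geq\vol(\ul)\geq\theta^d\,\vol(2\ur)\geq\theta^d\,c(0)=\theta^d.\eqno{\square}
$$

\paragraph{Proof of Corollary \ref{kostka}.}
Let $n=3$, so that $d=(m-1)(m-2)/2$. Choose a dominant integral weight $\nu$ so deep in the Weyl chamber that
$\nu+\mu$ and all the weights $\nu+w\lambda$, $\nu+w(\lambda+2\rho)$ for $w\in W$ are dominant. Set
$\ul=(\lambda,\nu,-w_0(\nu+\mu))$.

If $\nu'+\gamma$ is dominant for every weight $\gamma$ of $V_{\lambda'}$, then
$V_{\lambda'}\otimes V_{\nu'}$ is the sum of the modules $V_{\nu'+\gamma}$, with multiplicities
$K_{\lambda'\gamma}$. Hence for all $k\geq1$,
$$
c(k\ul)=K_{k\lambda,k\mu},\qquad c\big(k(\ul+2\ur)\big)=K_{k(\lambda+2\rho),k\mu}.
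$$
Dividing by $k^d$ and letting $k\to\infty$, we get $\vol(\ul)=\vol\,{\rm GT}(\lambda,\mu)$ and
$\vol(\ul+2\ur)=\vol\,{\rm GT}(\lambda+2\rho,\mu)$. Now apply Theorem \ref{main}. \qed

\end{document}
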